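\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\SL}{\operatorname{SL}}
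\newcommand{\Tr}{\operatorname{Tr}}

\title[Torsion Ceresa cycles without automorphisms]{Curves without automorphisms whose Ceresa cycle\\ is torsion modulo algebraic equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct curves over $\mathbb Q$ of genus three and four that have
no nontrivial automorphisms over $\mathbb C$ and whose Ceresa cycle is
torsion modulo algebraic equivalence. They are quotients of dihedral
covers of the line by a reflection, and they move in explicit pencils.

The curves of genus three lie on an irreducible surface in the moduli
space. For every curve $C$ on this surface, the cycle $3(C-C^-)$ is
algebraically trivial. For a very general one, $C-C^-$ has order
exactly three in the Griffiths group, and the Jacobian is simple with
real multiplication by $\mathbb Q(\cos(2\pi/9))$.
\end{abstract}

\maketitle

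\section{Introduction}

Let $C$ be a smooth projective complex curve, embedded in its Jacobian
by the choice of a point, and let $C^-$ be its image under $-1$. The
Ceresa cycle $Z_C=C-C^-$ is homologically trivial. Its class modulo
algebraic equivalence does not depend on the point. This class is zero
when $C$ is hyperelliptic, and Ceresa proved that it is nonzero for a
very general curve of genus at least three \cite{Ceresa}. A question
going back to Clemens asks whether the cycle can be trivial for a
nonhyperelliptic curve; see \cite{BLLS}.

Up to torsion, it can. Bisogno, Li, Litt and Srinivasan found a
nonhyperelliptic curve with torsion $\ell$-adic Ceresa class
\cite{BLLS}. Beauville and Schoen proved that the Ceresa cycle of
$y^3=x^4+x$ is torsion modulo algebraic equivalence \cite{BS}. Further
examples, for several equivalence relations, are due to Lilienfeldt
and Shnidman \cite{LiS}, Qiu and Zhang \cite{QZ}, and Laga and Shnidman
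\cite{LS}. The last paper treats all Picard curves. To our knowledge,
every curve of genus at least three for which such a result has been
proved has a nontrivial automorphism. This leaves the question whether
a torsion Ceresa cycle forces a symmetry of the curve. We show that,
for algebraic equivalence, it does not.

For $s\in\C\setminus\{0,\pm1\}$ consider the smooth projective curves
\begin{equation}\label{eq:X}
 X_{9,s}:\ w^3(sz^3+1)=z(z^3+s),\qquad
 X_{15,s}:\ w^3(sz^5+1)=z^5+s.
\end{equation}
Both have the involution $\iota(z,w)=(z^{-1},w^{-1})$. Put
$C_{m,s}=X_{m,s}/\langle\iota\rangle$.

\begin{introthm}[Two pencils]\label{thm:A}
The curves $C_{9,s}$ and $C_{15,s}$ are nonhyperelliptic of genus three
and four, respectively. Their Ceresa cycles are torsion modulo
algebraic equivalence. Neither family is isotrivial, and
\[
 \Aut_{\C}(C_{9,s})=\Aut_{\C}(C_{15,s})=\{1\}
\]
for all but finitely many $s$. This holds in particular if $s\in\Q$
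and $s\equiv1\pmod p$ for some prime $p\ge7$.
\end{introthm}

The curve $C_{9,s}$ is the plane quartic
\begin{equation}\label{eq:quartic}
 (x-s)\,y\,(y^2+3x^2-12)=(x^2+sx-2)(3y^2+x^2-4).
\end{equation}
The curve $C_{15,s}$ has the affine model
\begin{equation}\label{eq:genus4}
 (y^3-3y)(sU+1+s^2)=(1+s^2)U+4s,\qquad U=x^5-5x^3+5x.
\end{equation}
Taking $s=8$ gives an example over $\Q$ in each genus.

In genus three there is a second parameter, and we can determine the
order of the cycle. Recall that the Griffiths group is the group of
homologically trivial cycles, with integer coefficients, modulo
algebraic equivalence.

\begin{introthm}[The order in genus three]\label{thm:B}
There is an irreducible closed surface $\mathcal S\subset\mathcal M_3$
that contains all the curves $C_{9,s}$ and has the following properties.
\begin{enumerate}
\item For every $C\in\mathcal S$, the cycle $3Z_C$ is algebraically trivial.
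\item For very general $C\in\mathcal S$, the cycle $Z_C$ has order
exactly three in the Griffiths group of $\Jac C$. Moreover
$\End^0(\Jac C)=\Q(\cos(2\pi/9))$ and $\Aut(C)=\{1\}$.
\end{enumerate}
\end{introthm}

The first examples of nonzero torsion in a Griffiths group are due to
Schoen \cite{Schoen}. Part (2) shows that the Ceresa cycle of a plane
quartic can be such an element.

The tautological ring of $\Jac C$ is the smallest subring of the
rational Chow ring modulo algebraic equivalence that contains $[C]$ and
is stable under the Pontryagin product and under pullback and
pushforward by multiplication by integers \cite{Beauville04}.

\begin{introcor}\label{cor:C}
For $g=3$ and $g=4$ there are infinitely many curves $C$ of genus $g$
over $\Q$, pairwise nonisomorphic over $\C$, such that
$\Aut_{\C}(C)=\{1\}$ and Poincar\'e's formula
$[C]=\theta^{g-1}/(g-1)!$ holds in the rational Chow ring of $\Jac C$
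modulo algebraic equivalence. The tautological ring of $\Jac C$ is then
generated by the theta divisor $\theta$.
\end{introcor}

The dihedral group of order $2m$ acts on $X_{m,s}$. A reflection is
its own normalizer, so no rotation descends to $C_{m,s}$. The rotations
survive only as correspondences. This way of producing real
multiplication is well known; see \cite{TTV,Ellenberg}. We decompose
the modified diagonal of Gross and Schoen \cite{GS} according to triples
of characters of the rotation group. If three units modulo $9$ or $15$
have sum zero, then two of them are equal. Every component that
contributes to the quotient is therefore governed by divisors of degree
zero on a curve.

The use of a group action on the modified diagonal comes from
\cite{QZ}. The use of Kimura's finiteness theorem \cite{Kimura} for
Ceresa cycles comes from \cite{LS}. Assuming the Hodge conjecture, Laga
and Shnidman show that the Ceresa cycle of a curve $X$ is torsion
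modulo algebraic equivalence if $\bigwedge^3H^0(X,\Omega^1)$ has no
nonzero vector fixed by $\Aut(X)$. Pencils of dihedral covers are among
their examples, and the covers \eqref{eq:X} satisfy their condition.
Our argument is unconditional. It also applies to the quotients in
Theorem~\ref{thm:B}, for which we use no vanishing statement on the
cover itself. To find the order three we compute Harris's harmonic
volume \cite{Harris} on a chain of elliptic curves and apply the
Merkurjev--Suslin theorem.

We do not obtain a curve without automorphisms whose Ceresa cycle is
torsion modulo \emph{rational} equivalence, nor any example of genus
greater than four.

\section{Dihedral quotients}\label{sec:dihedral}

Let $m\in\{9,15\}$ and $\zeta=e^{2\pi i/m}$. Let
\[
 G=\langle\sigma,\iota:\ \sigma^m=\iota^2=1,\ \iota\sigma\iota=\sigma^{-1}\rangle
\]
act faithfully on a smooth projective connected curve $X$. Put
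$C=X/\langle\iota\rangle$ and let $f:X\to C$ be the quotient map.

\subsection{Eigenspaces}
For $j\in\Z/m\Z$ let $H_j\subset H^1(X,\C)$ be the subspace on which
$\sigma^*$ acts by $\zeta^j$. The involution $\iota$ exchanges $H_j$
and $H_{-j}$. The cup product pairs $H_j$ perfectly with $H_{-j}$ and
trivially with the other eigenspaces. For $j\ne0$, let $b_j$ be the
number of branch points of $X\to X/\langle\sigma\rangle$ whose inertia
group is not killed by the character $\sigma\mapsto\zeta^j$. The Euler
characteristic of the corresponding rank-one local system gives
\begin{equation}\label{eq:dim}
 \dim H_j=2g(X/\langle\sigma\rangle)-2+b_j\qquad(j\ne0).
\end{equation}
We consider actions that satisfy
\begin{equation}\label{eq:star}
 X/G\cong\PP^1,\qquad
 \dim H_j=\begin{cases}
 2&\text{if $j$ is a unit},\\
 0&\text{if $j$ is neither zero nor a unit}.
 \end{cases}
\end{equation}
The space $H_0$ need not vanish. The first condition says that $\iota$
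acts on it by $-1$.

\begin{lemma}\label{lem:genus}
If \eqref{eq:star} holds, then $C$ has genus $\varphi(m)/2$ and the
curve $X/\langle\sigma^{m/3},\iota\rangle$ is rational. In particular,
$C$ is trigonal and not hyperelliptic.
\end{lemma}

\begin{proof}
Each pair $\{j,-j\}$ of units contributes two dimensions to
$H^1(X,\C)^\iota$, and nothing else contributes. This gives the genus.
The invariants of $\sigma^{m/3}$ are the sum of the $H_j$ with
$3\mid j$, which is $H_0$. Hence $X/\langle\sigma^{m/3},\iota\rangle$
has genus zero, and $C$ maps to it with degree three. By the
Castelnuovo--Severi inequality, a curve with maps of degrees two and
three to $\PP^1$ has genus at most two.
\end{proof}

\begin{lemma}\label{lem:triples}
If $i,j,k$ are units modulo $m$ and $i+j+k=0$, then two of them are equal.
\end{lemma}

\begin{proof}
The three residues are nonzero modulo three and have sum zero, so they
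are congruent modulo three. After a change of sign they are all
congruent to one. For $m=9$ they lie in $\{1,4,7\}$, and $1+4+7=12$.
For $m=15$ they lie in $\{1,4,7,13\}$, and the sums of three distinct
elements are $12,18,21$ and $24$. None of these sums is divisible by $m$.
\end{proof}

\subsection{The two pencils}
On the curves \eqref{eq:X} put
\[
 \sigma(z,w)=(\zeta^3z,\zeta w)\quad(m=9),\qquad
 \sigma(z,w)=(\zeta^3z,\zeta^5w)\quad(m=15).
\]
Together with $\iota$, this defines an action of $G$.

\begin{proposition}\label{prop:models}
The action of $G$ on $X_{m,s}$ satisfies \eqref{eq:star}. The curve
$X_{m,s}$ has genus $\varphi(m)$, and $C_{m,s}$ is given by
\eqref{eq:quartic} or \eqref{eq:genus4}.
\end{proposition}

\begin{proof}
The quotient by $\langle\sigma\rangle$ is the line with coordinate
$u=z^{m/3}$. The branch points are $u=-s,-1/s$, with inertia of order
three, and $u=0,\infty$, with inertia of order nine for $m=9$ and five
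for $m=15$. Thus $b_j=4$ if $j$ is a unit, and $b_j=2$ for the other
nonzero $j$. Since $H_0=0$, formula \eqref{eq:dim} gives
\eqref{eq:star} and the genus.

Put $x=z+z^{-1}$. Then $[\C(C_{m,s}):\C(x)]=3$. For $m=9$ put
\[
 d=z-z^{-1},\qquad y=d\,\frac{w+1}{w-1},\qquad
 a=x^2+sx-2,\qquad b=x-s.
\]
The function $y$ is $\iota$-invariant. It does not lie in $\C(x)$,
because $w=(y+d)/(y-d)$ does not lie in $\C(z)$. The equation of
$X_{9,s}$ reads
\[
 \left(\frac{y+d}{y-d}\right)^3=\frac{z^2+sz^{-1}}{z^{-2}+sz}=\frac{a+bd}{a-bd}.
\]
This is equivalent to $b(y^3+3yd^2)=a(3y^2+d^2)$. Substituting
$d^2=x^2-4$ gives \eqref{eq:quartic}.

For $m=15$ put $y=w+w^{-1}$. Since $w$ has degree three over $\C(z)$,
again $y\notin\C(x)$. We have $y^3-3y=w^3+w^{-3}$ and $U=u+u^{-1}$.
Substituting $w^3=(u+s)/(su+1)$ gives \eqref{eq:genus4}.
\end{proof}

\section{The modified diagonal}\label{sec:diagonal}

We use Chow motives over $\C$ with coefficients in $K=\Q(\zeta)$, and
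write $\LL$ for the Lefschetz motive. For a motive $M$, let $A^i(M)$ be
the quotient of $\CH^i(M)$ by algebraic equivalence.

Let $Y$ be a curve with a point $e$. The projector
$\pi_Y=\Delta_Y-e\times Y-Y\times e$ defines the motive $h^1(Y)$. We
use the following standard facts; see \cite{Scholl}. Morphisms between
such motives are $K$-linear combinations of homomorphisms of Jacobians,
so they are determined by their action on cohomology. Moreover,
$\CH^1(h^1(Y))=\Pic^0(Y)\otimes K$, so
\begin{equation}\label{eq:A1}
 A^1(h^1(Y))=0.
\end{equation}
We also use Kimura's theorem in the following form \cite{Kimura}: a
direct summand of the motive of a product of curves is zero if its
cohomology is zero.

Let $\delta_Y\in\CH^2(h^1(Y)^{\otimes3})$ be the image of the small
diagonal of $Y^3$ under $\pi_Y^{\otimes3}$. It is the modified diagonal
of \cite{GS}:
\begin{align*}
 \delta_Y={}&\{(y,y,y)\}-\{(y,y,e)\}-\{(y,e,y)\}-\{(e,y,y)\}\\
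 &+\{(y,e,e)\}+\{(e,y,e)\}+\{(e,e,y)\}.
\end{align*}

Now let $X$ satisfy \eqref{eq:star}. The group $G$ acts on $h^1(X)$.
The idempotents of $K[\langle\sigma\rangle]$ give a decomposition
$h^1(X)=\bigoplus_jM_j$, where $M_j$ has complex cohomology $H_j$. In
particular, $M_j=0$ if $j$ is neither zero nor a unit. Let $N_j$ be the
summand of $M_j\otimes M_j$ fixed by the exchange of the two factors
of $X\times X$.

\begin{lemma}\label{lem:tate}
If $j$ is a unit, then $N_j\cong\LL$.
\end{lemma}

\begin{proof}
Since $H_j$ lies in odd degree, the cohomology of $N_j$ is the line
$\bigwedge^2H_j$. The graph of $\iota$ is invariant under the exchange
of factors. Its projection to $M_j\otimes M_j$ is therefore a class
$\gamma_j\in\CH^1(N_j)$.

The component of the diagonal in $H^1(X)\otimes H^1(X)$ is a
nondegenerate tensor in $\bigoplus_jH_j\otimes H_{-j}$. Hence the
corresponding component of the graph of $\iota$ is a nondegenerate
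tensor in $\bigoplus_jH_j\otimes H_j$. It follows that the cohomology
class of $\gamma_j$ spans $\bigwedge^2H_j$. Since $H_j$ and $H_{-j}$
are dual, the intersection number $\gamma_j\cdot\gamma_{-j}$ is nonzero.

The class $\gamma_j$ defines a morphism $\LL\to N_j$, and intersection
with $\gamma_{-j}$ defines a morphism $N_j\to\LL$. Their composite is a
nonzero scalar. Thus $\LL$ is a direct summand of $N_j$. The complement
has no cohomology, so it is zero by Kimura's theorem.
\end{proof}

\begin{proposition}\label{prop:vanishing}
If \eqref{eq:star} holds, then $\delta_C$ and $Z_C$ are torsion modulo
algebraic equivalence. Moreover, $[C]=\theta^{g-1}/(g-1)!$ in the
rational Chow ring of $\Jac C$ modulo algebraic equivalence, where
$g=g(C)$.
\end{proposition}

\begin{proof}
Choose $e\in X$ and use $f(e)$ as the point on $C$. Write
\[
 \delta_X=\sum_{i,j,k}\delta_{ijk},\qquad
 \delta_{ijk}\in A^2(M_i\otimes M_j\otimes M_k).
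\]

\smallskip
\noindent\emph{Step 1. If $i,j,k$ are units, then $\delta_{ijk}=0$.}
Any two points of $X$ are algebraically equivalent. Modulo algebraic
equivalence, $\pi_X$ therefore commutes with $\sigma$, and $\delta_X$
is fixed by $\sigma\times\sigma\times\sigma$. Hence $\delta_{ijk}=0$
unless $i+j+k=0$. In that case two of the indices are equal, by
Lemma~\ref{lem:triples}. The cycle $\delta_X$ is invariant under
permutations of the factors of $X^3$, so we may assume that $i=j$. The
same invariance, together with Lemma~\ref{lem:tate} and \eqref{eq:A1},
gives
\[
 \delta_{jjk}\in A^2(N_j\otimes M_k)\cong A^2(\LL\otimes M_k)=A^1(M_k)=0.
\]

\smallskip
\noindent\emph{Step 2. The modified diagonal of $C$.}
Let $\phi=\pi_C\circ f_*\circ\pi_X:h^1(X)\to h^1(C)$. We have
$(f\times f\times f)_*\delta_X=2\delta_C$, so
$\phi^{\otimes3}(\delta_X)=2\delta_C$. Since $\iota$ acts on $H_0$ by
$-1$, the map $f_*$ kills $H_0$. Thus $\phi$ kills $M_0$. Only triples
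of units can contribute to $\phi^{\otimes3}(\delta_X)$, and Step~1
shows that $\delta_C=0$ in $A^2(C^3)$. Extension of coefficients from
$\Q$ to $K$ is injective, so $\delta_C$ is torsion modulo algebraic
equivalence.

\smallskip
\noindent\emph{Step 3. The class of $C$ in its Jacobian.}
Work with rational coefficients modulo algebraic equivalence. Write
$[C]=\sum_{r\ge0}C_{(r)}$ for Beauville's decomposition, in which
$n_*C_{(r)}=n^{r+2}C_{(r)}$ and $C_{(0)}=\theta^{g-1}/(g-1)!$
\cite{Beauville86,Beauville04}. Pushing $\delta_C$ forward by the sum
map $C^3\to\Jac C$ gives
\[
 0=3_*[C]-3\cdot2_*[C]+3[C]=\sum_{r\ge0}(3^{r+2}-3\cdot2^{r+2}+3)\,C_{(r)}.
\]
The terms lie in distinct eigenspaces of $2_*$, and the coefficient is
positive for $r\ge1$. Hence $[C]=C_{(0)}$. This class is fixed by
$(-1)_*$, so $Z_C$ is torsion modulo algebraic equivalence.
\end{proof}

\section{Automorphisms in the two pencils}\label{sec:aut}

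\begin{proposition}\label{prop:aut}
Let $R$ be a complete discrete valuation ring of characteristic zero
with algebraically closed residue field, in which $30$ is invertible.
Suppose that $s\in R$ is different from $1$ and reduces to $1$. Then
$C_{m,s}$ has singular stable reduction and trivial geometric
automorphism group.
\end{proposition}

\begin{proof}
The equations \eqref{eq:X} define curves in $\PP^1\times\PP^1$ over
$R$ of bidegrees $(4,3)$ and $(5,3)$. Their arithmetic genera are six
and eight, so their generic fibres are smooth by
Proposition~\ref{prop:models}. Their special fibres are the nodal curves
\[
 (z^3+1)(w^3-z)=0,\qquad (z^5+1)(w^3-1)=0.
\]
The quotient by $\iota$ is a semistable model of $C_{m,s}$
\cite[Proposition~10.3.48]{Liu}. Since two is invertible, its special
fibre is the quotient of the special fibre. After a finite extension of
$R$, every geometric automorphism of $C_{m,s}$ extends to the stable
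model, and it is determined by its action on the special fibre
\cite[Theorem~1.11]{DM}. Let $\beta$ be such an automorphism.

\smallskip
\noindent\emph{The case $m=9$.}
The quotient of the special fibre has three smooth rational components.
Let $A$ be the image of $\{z=w^3\}$, with coordinate $t=w+w^{-1}$. The
image $B_0$ of $\{z=-1\}$ meets $A$ where $w^3=-1$, that is, at $t=-2$
and $t=1$. The other two lines $\{z^3=-1\}$ have a common image $B_1$.
It meets $A$ at the three roots of $t^3-3t-1$. The stable model is
obtained by contracting $B_0$, which identifies the points $t=-2$ and
$t=1$ of $A$.

The automorphism $\beta$ preserves both components, since exactly one
of them is singular. In the coordinate $v=(t-1)/(t+2)$ it preserves
$\{0,\infty\}$ and permutes the roots of
\[
 v^3+6v^2+3v-1.
\]
These roots have sum $-6$ and product $1$, and their inverses have sum
$3$. If $\beta(v)=\lambda/v$, then $3\lambda=-6$ and $\lambda^3=1$.
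This gives $9=0$ in the residue field, which is excluded. Thus
$\beta(v)=\lambda v$, and the sum of the roots gives $\lambda=1$. So
$\beta$ is the identity on $A$. It fixes three points of $B_1$ and is
therefore the identity.

\smallskip
\noindent\emph{The case $m=15$.}
The quotient of the special fibre has five smooth rational components.
Let $A$ be the common image of the two lines $\{w^2+w+1=0\}$. It is
isomorphic to either of them, and we use the coordinate $z$ on one. Let
$A'$ be the image of $\{w=1\}$, and let $B_0$ be the image of
$\{z=-1\}$. The other four lines $\{z^5=-1\}$ have two images $B_1$ and
$B_2$. Each $B_i$ meets $A'$ once. The curve $B_0$ meets $A$ at $z=-1$,
and each of $B_1,B_2$ meets $A$ in a pair of points $\{c,c^{-1}\}$. The
stable model is obtained by contracting $B_0$.

In the stable curve, $A$ is the only component with five nodes, and
$A'$ is the only component that meets $A$ exactly once. So $\beta$
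preserves $A$ and $A'$. On $A$ it fixes $z=-1$ and permutes the two
pairs $\{c,c^{-1}\}$. It commutes with $z\mapsto z^{-1}$, because this
is the only M\"obius transformation that exchanges the two points of
each pair. It therefore also fixes $z=1$. In the coordinate
$v=(z-1)/(z+1)$ we get $\beta(v)=\lambda v$. The two pairs are
$\{\pm v_1\}$ and $\{\pm v_2\}$, the roots of $5v^4+10v^2+1$. Since
$v_1^2+v_2^2=-2\ne0$, we have $\lambda^2=1$.

It follows that $\beta$ preserves $B_1$ and $B_2$. Hence $\beta$ fixes
the three nodes of $A'$ and is the identity on $A'$. Also $\beta^2$
preserves every component and fixes every node, so $\beta^2=1$. Since
two is invertible, the fixed scheme of $\beta$ in the smooth locus of
the stable model is smooth over $R$. It contains an open subset of
$A'$, so it has a component of relative dimension one. Thus $\beta$ is
the identity on the generic fibre.
\end{proof}

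\begin{proof}[Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:C}]
Proposition~\ref{prop:models}, Lemma~\ref{lem:genus} and
Proposition~\ref{prop:vanishing} give the first two assertions of the
theorem. Proposition~\ref{prop:aut} for $R=\C[[s-1]]$ shows that the
families are not isotrivial and that their generic members have no
nontrivial automorphisms. The latter is an open condition on $s$. For
the last assertion take $R$ to be the ring of Witt vectors of
$\overline{\mathbb F}_p$.

The integers $s>1$ with $s\equiv1\pmod7$ give infinitely many
isomorphism classes, since the families are not isotrivial.
Poincar\'e's formula holds by Proposition~\ref{prop:vanishing}. The
tautological ring is generated by the Fourier transforms of the classes
$C_{(r)}$ \cite{Beauville04}. Only $C_{(0)}$ is nonzero, and its
transform is $-\theta$.
\end{proof}

\section{A surface of plane quartics}\label{sec:surface}

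From now on $m=9$. We consider the connected $G$-covers $X\to\PP^1$
with five branch points, where the local monodromy is a reflection at
four points and a rotation of order three at the fifth.

The curve $X/\langle\sigma\rangle$ has genus one. The map
$X\to X/\langle\sigma\rangle$ has two branch points, with inertia of
order three. By \eqref{eq:dim}, condition \eqref{eq:star} holds. Thus
$C=X/\langle\iota\rangle$ is a plane quartic, and
Proposition~\ref{prop:vanishing} applies to it. Let $\mathcal S$ be the
closure in $\mathcal M_3$ of the set of these quartics.

Identify $G$ with the group of maps $x\mapsto a\pm x$ of $\Z/9\Z$. This
is the monodromy action for the degree-nine map $C\to\PP^1$. Write
$r_a(x)=a-x$. A cover is described by a generating tuple
$(r_{a_1},r_{a_2},r_{a_3},r_{a_4},\rho)$ with product one. Put
$d_i=a_i-a_{i+1}$, so that $r_{a_i}r_{a_{i+1}}$ is translation by
$d_i$. The conditions on the tuple are
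\[
 d_1+d_3=\pm3,\qquad (d_1,d_2)\not\equiv(0,0)\pmod 3.
\]
We shall let branch points collide. The limits are admissible
$G$-covers, and every admissible $G$-cover is a limit of smooth ones
\cite{ACV}.

\begin{proposition}\label{prop:surface}
The variety $\mathcal S$ is an irreducible surface. It contains
$C_{9,s}$ for every $s\ne0,\pm1$.
\end{proposition}

\begin{proof}
A braid move replaces $(r_a,r_b)$ by $(r_{2a-b},r_a)$. The moves on the
first and second pairs of adjacent entries preserve $d_1+d_3$ and act by
\[
 (d_1,d_2)\mapsto(d_1,d_1+d_2),\qquad (d_1,d_2)\mapsto(d_1-d_2,d_2).
\]
These maps generate $\SL_2(\Z/9\Z)$, which is transitive on the vectors
that are nonzero modulo three. Conjugation in $G$ changes the sign of
$d_1+d_3$ and shifts all the $a_i$ by any common amount. The space of
covers is therefore connected. It is smooth, so $\mathcal S$ is
irreducible.

The five branch points have two moduli. We check that a given $C$ comes
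from only finitely many covers, up to isomorphism. The degree-three map
$C\to X/\langle\sigma^3,\iota\rangle\cong\PP^1$ is totally ramified at
the image of a fixed point of $\sigma^3$. This image is a Weierstrass
point of $C$, and it determines the pencil. There are thus finitely many
choices for the map. Its Galois closure is $X$, which has genus seven
and hence finitely many actions of $G$. So $\dim\mathcal S=2$.

The cover $X_{9,s}\to X_{9,s}/G$ has four branch points. The local
monodromies are two reflections, a rotation of order three and a
rotation of order nine. Write the last one as a product of two
reflections, and attach to the base a line carrying two branch points
with these monodromies. This gives an admissible $G$-cover. In its
quotient by $\iota$, the part over the new line is a rational curve
attached to $C_{9,s}$ at a single point. Hence $C_{9,s}\in\mathcal S$.
\end{proof}

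Fix a smooth connected variety $B$ that carries a family of these
$G$-covers in which every isomorphism class occurs. The endomorphism
$\sigma+\sigma^{-1}$ of $\Jac X$ commutes with $\iota$. It induces an
endomorphism $T$ of $\Jac C$ with
\begin{equation}\label{eq:T}
 T\circ f_*=f_*\circ(\sigma+\sigma^{-1}).
\end{equation}
We have
\[
 H^1(C,\C)=V_1\oplus V_2\oplus V_4,\qquad f^*V_j=(H_j\oplus H_{-j})^\iota,
\]
where $T^*$ acts on $V_j$ by $\zeta^j+\zeta^{-j}$. The three planes
$V_j$ are defined over $\R$ and are mutually orthogonal for the cup
product. Each has Hodge types $(1,0)$ and $(0,1)$. They form local
systems on $B$, and the Galois group of $\Q(\zeta+\zeta^{-1})$ permutes
them cyclically. Put
\[
 \Lambda=H^3(\Jac C,\Z)\cap(V_1\wedge V_2\wedge V_4).
\]
This is a saturated lattice of rank eight and a sub-Hodge structure.
Its complexification contains $H^{3,0}(\Jac C)$.

\begin{proposition}\label{prop:monodromy}
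At a very general point of $B$, the Hodge structure $\Lambda_\Q$ is
irreducible and $\End^0(\Jac C)=\Q(T)\cong\Q(\cos(2\pi/9))$.
\end{proposition}

\begin{proof}
Let $\mathsf H$ be the identity component of the Zariski closure of the
monodromy group on $H^1(C,\Q)$. It is a semisimple group over $\Q$
\cite[\S4.2]{Deligne}, and
\[
 \mathsf H_\C\subset\SL(V_1)\times\SL(V_2)\times\SL(V_4).
\]
By Torelli's theorem and Proposition~\ref{prop:surface}, the image of
the period map has dimension two. So $\mathsf H$ is nontrivial. By
semisimplicity and Galois conjugation, it maps onto each factor.

Goursat's lemma now gives a partition of the three factors such that
the Lie algebra of $\mathsf H_\C$ has one simple factor for each part.
The partition is invariant under a cyclic permutation, so it has one
part or three. Suppose that it has one part. Then the $V_j$ are
isomorphic irreducible local systems on a finite cover of $B$. By the
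theorem of the fixed part \cite[\S4.1]{Deligne}, an isomorphism between
two of them has pure Hodge type, and this type must be $(0,0)$. The
Hodge structure on $H^1(C)$ is then determined by one line in $V_1$.
This contradicts the dimension of the period image. Hence
$\mathsf H_\C$ is the whole product.

At a very general point, $\mathsf H$ is contained in the Mumford--Tate
group \cite{Andre}. It acts irreducibly on
$\Lambda_\C\cong V_1\otimes V_2\otimes V_4$, and its commutant on
$H^1(C,\Q)$ is $\Q(T)$. Both assertions follow.
\end{proof}

\section{The order of the Ceresa cycle}\label{sec:order}

Let $J$ be a complex abelian variety. If $Z=\partial\Gamma$ is a
homologically trivial one-cycle on $J$, its Abel--Jacobi invariant is
\[
 \AJ(Z)\in\Hom(H^3(J,\Z),\R/\Z),\qquad \AJ(Z)(q)=\int_\Gamma q,
\]
where $q$ is represented by a translation-invariant form. We regard $q$
as an alternating trilinear form on $H_1(J,\R)$. If $Y\subset J$ is a
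curve and $a\in H_1(J,\R)$ represents a point of $J$, then
\begin{equation}\label{eq:translate}
 \AJ\bigl((Y+a)-Y\bigr)(q)=q([Y]\wedge a).
\end{equation}
Suppose that $J=\Jac Y$ and that the contraction of $q$ with $[Y]$ is
zero. We then call $q$ \emph{primitive}. By \eqref{eq:translate}, the
value $\AJ(Z_Y)(q)$ does not change when $Y$ is translated. Up to
normalization it is the harmonic volume of \cite{Harris}.

For the quartics of Section~\ref{sec:surface}, the classes in $\Lambda$
are primitive because the $V_j$ are mutually orthogonal. Let
$\nu:\Lambda\to\R/\Z$ be the restriction of $\AJ(Z_C)$.

\subsection{The harmonic volume}

\begin{lemma}\label{lem:constant}
We have $18\nu=0$. In particular, $\nu$ is locally constant on $B$.
\end{lemma}

\begin{proof}
Let $q\in\Lambda$, and let $q'$ be its pullback under
$f_*:\Jac X\to\Jac C$. Since $f_*Z_X=2Z_C$, we have
$2\nu(q)=\AJ(Z_X)(q')$. The class $q'$ lies in the sum of the spaces
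$H_i\wedge H_j\wedge H_k$ with $i=\pm1$, $j=\pm2$ and $k=\pm4$. It is
therefore primitive. The automorphism $\sigma$ of $\Jac X$ carries $X$
to a translate of itself, so $\AJ(Z_X)$ takes the same value on all the
classes $(\sigma^*)^nq'$. By Lemma~\ref{lem:triples}, $i+j+k\ne0$ for
all the indices above. Hence $\sum_{n=0}^8(\sigma^*)^nq'=0$, and
$9\AJ(Z_X)(q')=0$. The last assertion follows because $\nu$ varies
continuously.
\end{proof}

\begin{proposition}\label{prop:three}
At every point of $B$, the homomorphism $\nu$ has order exactly three.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:constant}, the order of $\nu$ is constant on $B$. We
compute it in a limit.

\smallskip
\noindent\emph{Step 1. A chain of elliptic curves.}
Take the tuple with $(d_1,d_2,d_3)=(3,1,3)$. Then $\rho$ is translation
by $3$. Let the first two branch points collide, and also the third and
fourth. The base degenerates to a chain of three lines, with the fifth
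branch point on the middle line. Let $X_0$ be the admissible cover and
put $C_0=X_0/\langle\iota\rangle$.

On the middle line the monodromy is translation by $3$ at both nodes
and at the branch point. The part of $C_0$ over this line thus consists
of three elliptic curves, indexed by the cosets of $3\Z/9\Z$. On each
outer line the monodromy group is $S_3$, with local monodromies of
orders $2,2,3$. It acts on the three cosets by a transposition. The
part of $C_0$ over an outer line therefore consists of a rational curve
joining two of the elliptic curves and a rational tail on the third.
The two transpositions are different, since $d_2=1$.

After contracting the rational curves we obtain a chain $E',E,E''$ of
elliptic curves. The two nodes on $E$ lie over the two nodes of the
base. In particular, $C_0$ is of compact type.

\smallskip
\noindent\emph{Step 2. The lattice.}
The curve $X_0$ has six components over the middle line, each with
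stabilizer $\langle\sigma^3\rangle$. They form two
$\langle\sigma\rangle$-orbits, which are exchanged by $\iota$. Either
orbit maps isomorphically to $E'\sqcup E\sqcup E''$. We use one orbit
to let $\sigma$ act on this disjoint union. It permutes the three
curves cyclically. On each of them $\sigma^3$ acts with three fixed
points, and on $E$ these include the two nodes.

Put $\omega=\zeta^3$. We obtain identifications
\[
 H_1(C_0,\Z)=\Z[\zeta],\qquad H_1(E',\Z)=\Z[\omega],\qquad
 H_1(E,\Z)=\zeta^k\Z[\omega]
\]
with $k\in\{1,2\}$, in which $\sigma$ is multiplication by $\zeta$. By
\eqref{eq:T}, $T$ is multiplication by $\zeta+\zeta^{-1}$. The
difference of the two nodes on $E$ is a nonzero point killed by
$1-\omega$. Up to sign it is represented by
\[
 a=\frac{\zeta^k}{1-\omega}.
\]

Choose a regular one-parameter smoothing with a section, coming from a
family of $G$-covers. The Jacobians extend to an abelian scheme, and
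the embeddings of the curves extend to a morphism into it. So $\Lambda$
extends across the special point, and $\nu$ extends continuously. Up to
translation, the limit of $C$ is the cycle $E+E''+(E'\pm a)$. Hence the
limit of $\nu$ is computed by the cycle $(E'+a)-(E'-a)$ or its
negative. By \eqref{eq:translate},
\begin{equation}\label{eq:limit}
 \nu(q)=\pm2\,q(1,\omega,a)\pmod\Z\qquad(q\in\Lambda).
\end{equation}
Since $3a\in\Z[\zeta]$, this shows that $3\nu=0$.

\smallskip
\noindent\emph{Step 3. $\nu\ne0$.}
Let $\tau_j$ be the automorphism $\zeta\mapsto\zeta^j$ of $K=\Q(\zeta)$.
As a linear form on $H_1(C_0,\Q)=K$, it belongs to $V_1$, $V_2$ or
$V_4$ according as $j=\pm1$, $\pm2$ or $\pm4$. Put
\[
 D(x_1,x_2,x_3)=\det\bigl(\tau_j(x_i)\bigr)_{i=1,2,3;\ j=1,2,4},\qquad
 D_0=(\zeta^2-\zeta)(\zeta^4-\zeta)(\zeta^4-\zeta^2).
\]
The value of $D$ on three powers of $\zeta$ is an alternating
polynomial in $\zeta,\zeta^2,\zeta^4$ with integer coefficients. So
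$D/D_0$ maps $\Z[\zeta]^3$ into $\Z[\zeta]$. For $c$ in the inverse
different of $K$, the form
\[
 q_c=\Tr_{K/\Q}(cD/D_0)
\]
is therefore integral. Each Galois conjugate of $D$ lies in
$V_1\wedge V_2\wedge V_4$, so $q_c\in\Lambda$.

The automorphisms $\tau_1$ and $\tau_4$ fix $\omega$, and
$\tau_2(\omega)=\omega^2$. Expanding the determinant gives
\[
 D(1,\omega,a)=\pm(\omega^2-\omega)\bigl(\tau_4(a)-a\bigr)
 =\pm\omega\zeta^k(\omega^k-1).
\]
At the prime $(1-\zeta)$ this element has valuation three, whereas
$D_0$ has valuation $1+3+1=5$. Hence $D(1,\omega,a)/D_0\notin\Z[\zeta]$.
By trace duality there is a $c$ with $q_c(1,\omega,a)\notin\Z$. This
number lies in $\frac13\Z$, so \eqref{eq:limit} gives $\nu(q_c)\ne0$.
\end{proof}

\subsection{The Griffiths group}
On an abelian threefold, one-cycles have codimension two. We use two
facts about cycles of codimension two on a smooth projective complex
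variety. First, the Abel--Jacobi map is injective on the homologically
trivial torsion classes in the integral Chow group. This follows from
the Merkurjev--Suslin theorem \cite{MS,CTSS} and Bloch's comparison of
his torsion cycle map with the Abel--Jacobi map \cite{Bloch}. Second,
the group $\CH^2_{\mathrm{alg}}$ of algebraically trivial classes is
divisible, and its torsion subgroup maps onto the torsion subgroup of
$\AJ(\CH^2_{\mathrm{alg}})$ \cite{Murre}. They have the following known
consequence.

\begin{lemma}\label{lem:MS}
Let $Z$ be a homologically trivial cycle of codimension two that is
torsion modulo algebraic equivalence. If
$\AJ(Z)\in\AJ(\CH^2_{\mathrm{alg}})$, then $Z$ is algebraically trivial.
\end{lemma}

\begin{proof}
By divisibility, we may subtract an algebraically trivial class and
assume that $Z$ is torsion in the Chow group. Then $\AJ(Z)$ is a torsion
point of $\AJ(\CH^2_{\mathrm{alg}})$. After subtracting an algebraically
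trivial torsion class, we have $\AJ(Z)=0$. Injectivity gives $Z=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The surface $\mathcal S$ is given by Proposition~\ref{prop:surface}.
Let $C$ be a member of the family over $B$, and put $J=\Jac C$.

The subspace $\bigoplus_j\bigwedge^2V_j$ of $H^2(J,\C)$ is defined over
$\Q$ and has type $(1,1)$. It is spanned by the classes of three
divisors $D_1,D_2,D_3$. The orthogonal complement of $\Lambda_\Q$ in
$H^3(J,\Q)$, for the cup product, is $\sum_i[D_i]\wedge H^1(J,\Q)$.
Indeed, after complexification both spaces are the sum of the six
spaces $\bigwedge^2V_j\wedge V_k$ with $j\ne k$. Since $\Lambda$ is
saturated, the homomorphisms $H^3(J,\Z)\to\R/\Z$ that vanish on
$\Lambda$ form a connected subtorus. It follows that each of them is
the Abel--Jacobi invariant of a cycle $\sum_iD_i\cdot\alpha_i$ with
$\alpha_i\in\Pic^0(J)$. Such cycles are algebraically trivial.

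By Proposition~\ref{prop:three}, $\AJ(3Z_C)$ vanishes on $\Lambda$.
Proposition~\ref{prop:vanishing} and Lemma~\ref{lem:MS} now show that
$3Z_C$ is algebraically trivial. Algebraic triviality is preserved under
specialization, so this holds at every point of $\mathcal S$. This
proves (1).

The image of $\CH^2_{\mathrm{alg}}(J)$ under the Abel--Jacobi map is
the subtorus attached to a sub-Hodge structure of $H^3(J,\Q)$ of type
$(2,1)+(1,2)$. For very general $C$, the Hodge structure $\Lambda_\Q$
is irreducible by Proposition~\ref{prop:monodromy}, and it has a
nonzero part of type $(3,0)$. The two structures are therefore
orthogonal. So the Abel--Jacobi invariant of every algebraically trivial
cycle vanishes on $\Lambda$. Since $\nu\ne0$, the cycle $Z_C$ is not
algebraically trivial, and its order is three.

Proposition~\ref{prop:monodromy} also gives the endomorphism algebra.
It is a field whose only roots of unity are $\pm1$, and $C$ is not
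hyperelliptic. Hence $\Aut(C)=\{1\}$; see \cite[Lemma~6.2]{Tafazolian}.
\end{proof}

\end{document}
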